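\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\simtimes}{\mathbin{\widetilde{\times}}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Xo}{X^\circ}

\title{\large\bf BRANCHED COVERINGS OF 4-MANIFOLDS\\ BY SURGERY ON SYMMETRIC SPHERES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Piergallini and Zuddas determined the closed oriented 4-manifolds that are branched coverings of $\CP^2$, $S^2\times S^2$, $S^2\simtimes S^2$ or $S^3\times S^1$. We prove their theorem, with all its degree bounds, by a single argument that works for every base. It uses neither their extension theorem nor the theory of ribbon surfaces and covering moves behind it. The main step makes a link of 2-spheres symmetric by cutting Whitney discs in half.

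\medskip\noindent
{\sl Keywords}\/: branched covering, 4-manifold, surgery, Whitney move.

\smallskip\noindent
{\sl AMS Classification}\/: 57M12 (primary), 57K40, 57R65 (secondary).
\end{abstract}

\section{Introduction}

Every closed connected oriented PL 4-manifold is a simple branched covering of $S^4$. Four sheets suffice if the branch surface may have transversal double points \cite{Pi95}, and five if it has to be embedded \cite{IP02}. Piergallini and Zuddas \cite{PZ21} found the corresponding results for five other bases, stated in Theorem \ref{main} below. With Bais \cite{BPZ26}, they have recently treated all the bases that can be built without 1- and 3-handles.

In both of the last two papers, a covering is constructed by hand over part of the base and is then completed by the extension theorem of \cite{PZ19}. Most of the difficulty lies in that theorem. It rests on the representation of 2-handlebodies by labelled ribbon surfaces \cite{Mo78}, on the extensive calculus of covering moves for such surfaces \cite{BP12}, and on the elimination of singularities from branch surfaces \cite{Pi95,IP02}.

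The purpose of this paper is to replace that whole chain by a direct argument. The only results on branched coverings that we quote are the Clebsch--Hurwitz theorem on coverings of a disc and the description of two quotients by complex conjugation. No diagrams, covering moves or cusps occur. The five bases are distinguished only at the end, where a continuous map of the right degree has to be exhibited.

The idea is the following. Gluing $d$ copies of the base $N$ along slits gives an obvious branched covering $X\to N$. By bordism theory, after some standard summands are added to $X$, the manifold to be represented is obtained from $X$ by surgery on 2-spheres. If each sphere is symmetric, in the sense that the covering folds it onto a disc, then the surgery simply compresses the branch surface along these discs. It is not hard to find symmetric \emph{immersed} spheres in the right regular homotopy classes. The key point, Proposition \ref{symm}, is that with four sheets the symmetry can be kept during finger and Whitney moves.

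Realizing a symmetric surgery by a change of the branch set is an idea of Montesinos \cite{Mo75,Mo78}, see also Edmonds \cite{Ed78} and Hilden and Montesinos \cite{HM80}. Lemma \ref{nodes} adapts the cobordism argument of Iori and Piergallini \cite{IP02}, and the lattice computations are essentially those of \cite{PZ21}. To our knowledge, Proposition \ref{symm} and its use here are new.

Branched coverings are understood to preserve the orientation. We write $\beta_M$ for the intersection form of $M$, $b_2^\pm(M)$ for its positive and negative indices, and $S^2\simtimes S^2\cong\CP^2\#\CPbar^2$ for the non-trivial $S^2$-bundle over $S^2$.

\begin{theorem}[Piergallini--Zuddas]\label{main}
Let $M$ be a closed connected oriented PL $4$-manifold. For each $N$ in the table, $M$ is a branched covering of $N$ if and only if the stated condition holds.
\[
\begin{array}{cllcc}
 & N & \text{condition} & \beta_M \text{ odd} & \beta_M\text{ even}\\ \hline
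\rule{0pt}{2.8ex}(a)& \CP^2 & b_2^+(M)\geq1 & 5\ \ (9\text{ if }b_2(M)=1) & 6\\
(b)& \CPbar^2 & b_2^-(M)\geq1 & 5\ \ (9\text{ if }b_2(M)=1) & 6\\
(c)& S^2\simtimes S^2 & b_2^+(M),\,b_2^-(M)\geq1 & 5 & 6\\
(d)& S^2\times S^2 & b_2^+(M),\,b_2^-(M)\geq1 & 6 & 5\\
(e)& S^3\times S^1 & b_1(M)\geq1 & 5 & 5
\end{array}
\]
When it holds, there is a simple covering $M\to N$ of degree $4$ branched over a closed locally flat self-transversally immersed PL surface. There is also a simple covering of the degree given in the last two columns, branched over a closed locally flat embedded PL surface.
\end{theorem}

We deduce it from the next statement, which is modelled on a theorem of Edmonds in dimension three \cite{Ed79}.

\begin{theorem}\label{general}
Let $M$ and $N$ be closed connected oriented PL $4$-manifolds, and suppose that some map $M\to N$ of degree $d\geq4$ is surjective on fundamental groups. Then there is a simple $d$-fold covering $M\to N$ branched over a closed locally flat self-transversally immersed PL surface, which can be taken embedded if $d\geq5$.
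\end{theorem}

\section{Preliminaries}

Since PL 4-manifolds are smoothable, we work with smooth manifolds. Let $p\colon X\to N$ be a map of degree $d$ between closed connected oriented 4-manifolds, which in suitable oriented charts is everywhere either the identity or $(z,w)\mapsto(z^2,w)$. Its critical points form the \emph{ramification surface} $R\subset X$, and $B=p(R)$ is the \emph{branch surface}. We call $p$ a \emph{covering}, for short, if $p_{|R}$ is a self-transversal immersion and the monodromy group over $N-B$ is the full symmetric group. The double points of $B$ are called \emph{nodes}. Lifting a triangulation of $(N,B)$ turns a covering into a simple PL branched covering of the kind required by the theorems.

A \emph{link} is a finite disjoint union of embedded 2-spheres with trivial normal bundles. Surgery on it replaces a neighborhood $S^2\times B^2$ of each component by $B^3\times S^1$. Besides general position, the proof of Theorem \ref{general} uses five classical facts.

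\begin{itemize}
\item[(F1)] Two maps from closed oriented 4-manifolds to $N$ are bordant if they have the same degree and their domains have the same signature. This follows from $\Omega_1=\Omega_2=\Omega_3=0$ and $\Omega_4\cong\mathbb Z$ \cite{CF64,Ki89}.

\item[(F2)] A connected 5-dimensional cobordism with connected ends, both of which surject onto its fundamental group, can be built with 2- and 3-handles only \cite{Wa71}.

\item[(F3)] Two immersed discs in an oriented 4-manifold that agree near the boundary are regularly homotopic relative to a neighborhood of it, provided that they are homotopic relative to it and have the same relative normal Euler number. A local kink changes this number by $\pm2$. A generic regular homotopy of surfaces is a sequence of ambient isotopies, finger moves and Whitney moves, the latter along embedded framed discs whose interiors miss the surface (\cite{Hi59}, \cite[Chapter 1]{FQ90}).

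\item[(F4)] (Clebsch--Hurwitz, see \cite{Kl88}.) Consider a connected simple branched covering of a disc with $k$ branch points, and a base point on the boundary. Any sequence of $k$ transpositions that generate the symmetric group, and whose product is the boundary monodromy, is the monodromy sequence of some system of disjoint arcs from the base point to the branch points.

\item[(F5)] The quotients of $\CP^2$ and $\CP^1\times\CP^1$ by complex conjugation are diffeomorphic to $S^4$ \cite{Ku74,Ma73}.
\end{itemize}

\section{Symmetric spheres}

In this section $p\colon X\to N$ is a covering of degree $d\geq4$ without nodes. We put
\[
\Xo=X-R,\qquad Y=\{(x,x')\in \Xo\times \Xo : x\neq x',\ p(x)=p(x')\}.
\]
The two projections $q,q'\colon Y\to\Xo$ are local diffeomorphisms, and the exchange of coordinates is a free involution $\iota$ of $Y$. If $x'$ is also allowed to lie in $R$, then $q$ becomes a simple $(d-1)$-fold covering of $\Xo$ branched over $R'=\Xo\cap p^{-1}(B)$, and $Y$ is its unramified part. Its monodromy group is the stabilizer of one sheet of $p$. Hence:
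\begin{itemize}
\item[$(*)$] every transposition of the $d-1$ sheets of $q$ is the monodromy of a meridian of $R'$, joined to the base point by a suitable arc.
\end{itemize}

Let $S$ be a finite disjoint union of 2-spheres, $E$ the union of their equators, and $r\colon S\to S$ the reflection in $E$.

\begin{definition}
An immersion $f\colon S\to X$ is \emph{symmetric} if $pfr=pf$, $f^{-1}(R)=E$, $f_{|E}$ is injective, and $f(rs)\neq f(s)$ for $s\notin E$. In this case it lifts to
\[
\widehat f=(f,fr)\colon S-E\to Y,\qquad \widehat f r=\iota\widehat f.
\]
We say that $f$ is \emph{separated} if $\widehat f$ is injective.
\end{definition}

If $f$ is symmetric, then $pf(S)$ is a union of immersed discs with boundary on $B$. Any change of $\widehat f$ on a compact part of the open northern hemispheres extends by symmetry to a change of $f$. Since $Y\to N$ is a local diffeomorphism, a small change of this kind puts the interiors of the discs in general position with respect to themselves and to $B$. We then call $f$ \emph{generic}. A generic $f$ is self-transversal.

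\begin{proposition}\label{surgery}
Surgery on a symmetrically embedded link yields a $d$-fold covering of $N$ with an even number of nodes.
\end{proposition}

\begin{proof}
We may assume that the embedding $f$ is generic. The reflection of $f(S)$ extends to an involution $\tau$ of a neighborhood $T$ with $p\tau=p$, because near $R$ it is given by $(z,w)\mapsto(-z,w)$, and elsewhere $p$ is a local diffeomorphism. Thus $p_{|T}$ is the double branched covering $T\to T/\tau$ followed by a local diffeomorphism $T/\tau\to N$.

Each sphere covers an embedded disc $D\subset T/\tau$ that meets the branch surface exactly in $\partial D$. Along $\partial D$, this surface determines a line field normal to $D$. The obstruction to extending it over $D$, counted in half turns, is the normal Euler number of the sphere, since the two hemispheres contribute equally. So it vanishes, and $D$ has a thickening $D\times[-1,1]$ that meets the branch surface in $\partial D\times[-1,1]$. Replace this annulus by $D\times\{\pm1\}$.

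The effect on $T$ is the required surgery. Indeed, the compression is modelled by passing from $t=1$ to $t=-1$ in the family of surfaces $\{x_1^2+x_2^2-x_3^2=t,\ x_4=0\}\subset\mathbb R^4$. The double coverings $(u+iv)^2=x_1^2+x_2^2-x_3^2-t+ix_4$ are the level sets
\[
x_1^2+x_2^2+v^2-x_3^2-u^2=t,
\]
and these change by surgery on the sphere $x_3=u=0$, which lies over $D$.

Composing with $T/\tau\to N$, and keeping $p$ outside $T$, we get the new covering. Nothing has changed away from a neighborhood of $pf(S)$, so the degree is $d$ and the monodromy group is still full. There are two nodes for each interior intersection of the discs with $B$, and four for each of their double points.
\end{proof}

To make a link symmetric we need a lemma in dimension two.

\begin{lemma}\label{disc}
Let $\Delta$ be a disc bounded by two arcs $\alpha,\beta$ from $x$ to $y$. Consider a connected simple covering of $\Delta$ of degree $n\geq3$ with at least $6n$ branch points. Let $\widehat\alpha,\widehat\beta$ be disjoint lifts of $\alpha,\beta$, and let $\widehat z_1,\dots,\widehat z_m$ be lifts of distinct interior points $z_1,\dots,z_m$ that are not branch points. Then some arc from $x$ to $y$ cuts $\Delta$ into discs $\Delta_\alpha\supset\alpha$ and $\Delta_\beta\supset\beta$ which have disjoint unramified lifts $\widehat\Delta_\alpha\supset\widehat\alpha$ and $\widehat\Delta_\beta\supset\widehat\beta$, with all the $\widehat z_k$ in $\Int\widehat\Delta_\alpha$.
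\end{lemma}

\begin{proof}
Number the points over $x$ and over $y$ so that $\widehat\alpha$ joins those numbered 1 and $\widehat\beta$ those numbered 2. Lifting $\alpha$ and $\beta$ then defines permutations $\sigma$ and $\rho$ that fix 1 and 2, respectively, and the boundary monodromy is $\sigma\rho^{-1}$.

Write $\sigma$ as a product of transpositions generating the stabilizer of 1, and $\rho^{-1}$ as a product of transpositions generating the stabilizer of 2. Fewer than $3n$ factors suffice for each. Together they generate the symmetric group, as $n\geq3$. Their total number has the parity of the number of branch points, so by inserting pairs of equal factors we can make the two numbers agree. Realize this sequence by a system of arcs from $x$, using (F4), and let $\gamma$ be an arc from $x$ to $y$ separating the first group of arcs from the second. Sheet 1 is unramified on the side of $\alpha$, and sheet 2 on the side of $\beta$. These two lifts are disjoint, since they differ at $x$ and hence all along $\gamma$.

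The covering is connected, so each $\widehat z_k$ can be joined to $\Int\widehat\Delta_\alpha$ by a path. Push the points $z_k$ along the projections of such paths, one at a time, avoiding the branch points and one another. This gives an isotopy $h_t$ of $\Delta$, fixing the boundary and the branch points, whose lift carries every $\widehat z_k$ into $\Int\widehat\Delta_\alpha$. Replace $\gamma$ by $h_1^{-1}(\gamma)$.
\end{proof}

We write $f\simeq g$ if $f$ and $g$ are joined by a regular homotopy that is constant near $E$ and keeps $S-E$ inside $\Xo$.

\begin{proposition}\label{symm}
Let $f$ be a separated symmetric immersion and $g\simeq f$ an embedding. Then $g(S)$ is ambient isotopic to the image of a symmetric embedding.
\end{proposition}

\begin{proof}
By (F3) and induction, it is enough to prove the following: if $f$ is generic and separated, then the result of one finger or Whitney move in $\Xo$ is ambient isotopic in $\Xo$ to a separated symmetric immersion. We will move $\widehat f$ by a compactly supported isotopy of $Y$ that commutes with $\iota$. This automatically keeps $f$ symmetric and separated.

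\smallskip
\emph{Finger move.} Let $c$ be the guiding arc, from $f(s_0)$ to $f(s_1)$, and let $\widehat c$ be its lift by $q$ starting at $\widehat f(s_0)$. By $(*)$, after pushing $c$ across $R'$ if necessary, $\widehat c$ does not end at $\widehat f(s_1)$. By general position, $p$ embeds $c$ in $N-B$, and $p(c)$ meets $pf(S)$ only at its ends, which are not double points. Then the arc $q'(\widehat c\,)$ meets $f(S)\cup c$ only at its initial point. Push a finger of $\widehat f$ along $\widehat c$, and symmetrically along $\iota(\widehat c\,)$. In $\Xo$, the first push is the given finger move and the second is an ambient isotopy.

\smallskip
\emph{Whitney move.} Let $\Delta\subset\Xo$ be the Whitney disc, bounded by $f(\alpha)$ and $f(\beta)$, where $\alpha,\beta\subset S-E$ are disjoint arcs. We first adjust $\Delta$ by three isotopies through Whitney discs, which affect the result of the move only by ambient isotopy.

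Each of $\alpha,\beta$ lies in one hemisphere, so it misses its own mirror image. Since $f$ is generic and separated, the end points of $r\beta$ are not sent to double points of $f$. So we can slide the intersections of $\alpha$ with $r\beta$ off an end of $r\beta$, and make $\alpha,\beta,r\alpha,r\beta$ pairwise disjoint. Next, by $(*)$, we push fingers of $\Int\Delta$ across $R'$ until $q$ is connected over $\Delta$ and has at least $6(d-1)$ branch points there. Finally, we put $p(\Delta)$ in general position. Then $p$ embeds $\partial\Delta$ away from $B$, from $p(\Int\Delta)$ and, except at the corners, from the double points of $pf(S)$. Moreover, $p(\Int\Delta)$ meets $B$, $pf(S)$ and itself transversally, in finitely many distinct points.

Now we prescribe some lifts, using $d\geq4$. If $z\in\Int\Delta$ and $p(z)\in pf(S)$, then the fiber of $p$ through $z$ has three points on $f(S)\cup\Delta$, and we choose a fourth point $z^*$ in it. If $z_1\neq z_2$ are points of $\Int\Delta$ in the same fiber, we choose in it a third point $z_1^*$ and a fourth point $z_2^*$. Apply Lemma \ref{disc} to the covering $q$ over $\Delta$, the disjoint arcs $\widehat f(\alpha),\widehat f(\beta)$, and all the points $(z,z^*)$. We obtain disjoint discs $\widehat\Delta_\alpha,\widehat\Delta_\beta\subset Y$ over the two halves of $\Delta$.

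The discs $q'(\widehat\Delta_\alpha)$ and $q'(\widehat\Delta_\beta)$ are embedded and disjoint, and they meet $f(S)\cup\Delta$ only in $f(r\alpha)$ and $f(r\beta)$. Indeed, any other coincidence would occur in one of the fibers just considered, where the choice of the points $z^*$ excludes it. In particular, the four discs $\widehat\Delta_\alpha,\widehat\Delta_\beta,\iota\widehat\Delta_\alpha,\iota\widehat\Delta_\beta$ have pairwise disjoint neighborhoods in $Y$, each of which is embedded by $q$.

The Whitney move can be performed by pushing the branch of $f$ along $\alpha$ across $\Delta_\alpha$, and the branch along $\beta$ across $\Delta_\beta$, both slightly beyond the dividing arc. Lift these two pushes to the neighborhoods of $\widehat\Delta_\alpha$ and $\widehat\Delta_\beta$, and copy them by $\iota$. In $\Xo$, the copies push $f$ across $q'(\widehat\Delta_\alpha)$ and $q'(\widehat\Delta_\beta)$. These discs meet nothing else, so the copies are ambient isotopies.
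\end{proof}

\section{Model coverings and surgery links}

Fix $N$ and $d\geq4$. Choose disjoint 3-dimensional handlebodies $H_1,\dots,H_{d-1}\subset N$, each of which surjects onto $\pi_1(N)$, and disjoint regular neighborhoods $V_i$ of them. If $N$ is simply connected, these can be balls. Take $d$ copies of $N$ and, for each $i$, cut the copies $i$ and $i+1$ along $H_i$ and reglue them crosswise. The result is a covering branched over the surfaces $\partial H_i$, with monodromies $(i\ \,i{+}1)$. By van Kampen's theorem, it induces an isomorphism of fundamental groups.

Let $P$ be $\CP^2$, $\CPbar^2$ or $S^2\times S^2=\CP^1\times\CP^1$, equipped with complex conjugation. Let $U\subset V_i$ be a small ball centered on the branch surface, and $\widetilde U$ the ball that doubly covers it. To \emph{insert $P$ in $V_i$} means to replace $\widetilde U$ by its equivariant connected sum with $P$ at fixed points. By (F5), the quotient is still $U$. So a covering $p\colon X\to N$ is turned into a covering $X\#P\to N$, homotopic to the collapse of $P$ followed by $p$, and the real locus of $P$ is summed to $R$.

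In $\CP^1\times\CP^1$ we will use the spheres
\[
a=\CP^1\times\{\sqrt{-1}\},\qquad b=\{\sqrt{-1}\}\times\CP^1,\qquad A=\CP^1\times\{0\}.
\]
The sphere $A$ is symmetric and parallel to $a$, and surgery on either of them removes the summand. The real locus is an unknotted torus in the open 4-ball complementary to $a\cup b$. So, as far as the pair $(X,R)$ is concerned, inserting $S^2\times S^2$ amounts to adding a trivial handle to $R$ and then summing $X$ with $S^2\times S^2$ away from the new surface.

A \emph{model} is a covering $p\colon X\to N$ obtained from the initial one by insertions. It is \emph{full} if $\CP^2$ has been inserted in every $V_i$. The ramification surface of a model has one component $R_i$ over each $V_i$, and $\pi_1(R_i)\to\pi_1(N)$ is onto.

\begin{lemma}\label{lift}
A full model has the following properties.
\begin{itemize}
\item[(a)] $p_*\colon\pi_1(\Xo)\to\pi_1(N)$ is an isomorphism.
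\item[(b)] For $y_0,y_1\in Y$, every path in $\Xo$ from $q(y_0)$ to $q(y_1)$ is homotopic to the projection of a path from $y_0$ to $y_1$.
\item[(c)] For $y\in Y$ and $\xi\in\pi_2(\Xo,q(y))$ with $p_*\xi=0$, there is $\eta\in\pi_2(Y,y)$ with $q_*\eta=\xi$ and $q'_*\eta=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $N_0=N-\bigcup_i\Int V_i$ and $N_i=N_0\cup V_i$. The sheets give sections $s_1,\dots,s_d$ over $N_0$, and $s_j$ extends over $N_i$ if $j\neq i,i+1$. Let $X_i\subset\Xo$ be the part over $N_i$ formed by the sheets $i$ and $i+1$. A generic line in the inserted $\CP^2$ meets $R_i$ in a single point, so the meridian of $R_i$ is null-homotopic in $X_i$. Van Kampen's theorem now gives (a), and also $\pi_1(X_i)\cong\pi_1(N)$.

For (b) and (c) we may pull everything back to the universal covering of $N$, and we do so without changing the notation. Now $N$, $N_0$, $\Xo$ and the $X_i$ are simply connected, so their groups $\pi_2$ and $H_2$ coincide. Also $Y$ is connected, since the monodromy group still contains every $(i\ \,i{+}1)$. This proves (b).

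Let $K=q_*(\ker q'_*)\subset\pi_2(\Xo)$. If two spheres in $Y$ have homotopic second components, then their first components are congruent modulo $K$. Applying this to the spheres $(s_j\psi,s_k\psi)$, with $\psi$ a sphere in $N_0$, we see that all the $s_j$ induce the same homomorphism $\pi_2(N_0)\to\pi_2(\Xo)/K$. Each $V_i$ is a neighborhood of a graph, so $\pi_2(N_0)\to\pi_2(N)$ is onto, with kernel generated by the meridian spheres of these graphs. A meridian sphere of $V_i$ is killed by $s_j$ for $j\neq i,i+1$. We therefore get a homomorphism $s\colon\pi_2(N)\to\pi_2(\Xo)/K$.

We claim that $\xi\equiv s(p_*\xi)$ for every $\xi$, which implies (c). By general position, every sphere in $\Xo$ can be pushed into $X_1\cup\dots\cup X_{d-1}$. Only consecutive terms of this union meet, and $X_{i-1}\cap X_i=s_i(N_0)$ is simply connected. So, by Mayer--Vietoris, it suffices to consider a sphere $\varphi$ in one $X_i$. Homotope $p\varphi$ within $N_i$ to a sphere $\psi$ in $N_0$, and take $j\neq i,i+1$. Comparing $(\varphi,s_jp\varphi)$ with $(s_i\psi,s_j\psi)$ gives $\varphi\equiv s_i\psi$, as claimed.
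\end{proof}

In the next two propositions, $M$ satisfies the hypothesis of Theorem \ref{general}.

\begin{proposition}\label{link}
There are a full model $p\colon X\to N$ and a link $L\subset\Xo$ such that $p_{|L}$ is null-homotopic and surgery on $L$ yields $M$.
\end{proposition}

\begin{proof}
Starting from the initial covering, insert copies of $\CP^2$ or $\CPbar^2$ in $V_1$ until $X$ has the signature of $M$. By (F1), there is a connected bordism $\Phi\colon W\to N$ from $p$ to the given map $M\to N$. After surgery on finitely many circles in $W$, the map $\Phi$ induces an isomorphism of fundamental groups. By (F2), $W$ is then built on $X$ with 2- and 3-handles.

Since $\pi_1(X)\cong\pi_1(W)$, the attaching circles of the 2-handles bound singular discs in $X$. The map $\pi_2(X)\to\pi_2(N)$ is onto, thanks to the section $s_1$. So we can choose each disc in such a way that $\Phi$ is null-homotopic on its union with the core of the handle. Shrink the circles along these discs, by an isotopy. The middle level of $W$ then appears as the sum of $X$ with copies of $S^2\times S^2$ and $\CP^2\#\CPbar^2$, and on it $\Phi$ is homotopic to the collapse followed by $p$. Insert these summands in $V_1$, and call $X$ the new model. The attaching spheres of the 3-handles form a link $L\subset X$ with all the required properties, except that it may meet $R$ and the model is not yet full.

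Along a closed surface $F$ transversal to $R$, the differential of $p$ is an isomorphism except at $F\cap R$, where it has the form $\operatorname{diag}(2z,1)$. Hence
\[
\#(F\cap R)\equiv w_2(X)[F]+w_2(N)[p(F)]\pmod 2.
\]
So each component of $L$ meets $R$ an even number of times. The same holds for each $R_i$ separately, because $R_2,\dots,R_{d-1}$ bound lifts of the handlebodies. Now make the model full by inserting both $\CP^2$ and $\CPbar^2$ in every $V_i$, away from $L$, and add to $L$ a fiber of each new summand $S^2\simtimes S^2$. Surgery on $L$ still yields $M$. Each new sphere meets only one $R_i$, so the parity statement remains true.

Pair off the points of each $L\cap R_i$ by disjoint arcs in $L$, and tube $R$ along these arcs. The resulting surface $R^+$ misses $L$. We claim that the tubes are trivial handles (compare \cite{Bo88}). By Lemma \ref{lift}(a), the boundary of a tubular neighborhood of $R_i$ surjects onto $\pi_1(\Xo)$. So, letting their ends slide on $R$, the arcs are homotopic, and hence isotopic, to short trivial arcs. A trivial arc carries two tubes up to isotopy, of which one respects the local orientation of $R$ and one does not. Sliding one end around $\RP^1\subset\RP^2$ in the inserted $\CP^2$ exchanges the two, and it leaves the arc trivial, again by Lemma \ref{lift}(a). This proves the claim.

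Thus, after an ambient isotopy that carries $L$ along, $R^+$ is $R$ with trivial handles added inside small balls $\widetilde U$. Inserting $S^2\times S^2$ in these balls gives a full model whose ramification surface is $R^+$. It remains to add to $L$ the sphere $a$ of each new summand.
\end{proof}

\begin{proposition}\label{start}
There are a full model, a separated symmetric immersion $f$, and an embedding $g\simeq f$ whose image is a link on which surgery yields $M$.
\end{proposition}

\begin{proof}
Take $X$ and $L$ from Proposition \ref{link}. For each component of $L$ choose a small symmetric sphere $\{\operatorname{Im}z=0,\ |z|^2+|w|^2=\varepsilon^2\}$ around a point of $R$, and call $f_0$ the resulting embedding. Tube its northern hemispheres to the components of $L$, inside $\Xo$ and away from the 3-balls bounded by the small spheres. This gives an embedding $g$ with image isotopic to $L$.

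Each northern hemisphere of $g$ differs from that of $f_0$ by a class $\xi\in\pi_2(\Xo)$ with $p_*\xi=0$. Represent the class $\eta$ of Lemma \ref{lift}(c) by an immersed sphere in $Y$. Its normal Euler number is even, because its image under $q'$ is null-homotopic, so we can make it zero by adding kinks. Summing these spheres to the northern hemispheres of $\widehat f_0$, we get a symmetric immersion $f$. By (F3), applied to each hemisphere, $f\simeq g$.

Regard $\widehat f$ as a self-transversal immersion of the open northern hemispheres into $Y/\iota$. Then $f$ is separated exactly when this has no double points. We remove them one at a time by Norman's trick \cite{No69}.

Suppose that the hemispheres $D_1$ and $D_2$, possibly equal, cross at a point $y$. Insert $S^2\times S^2$ in a ball $U\subset V_1$ that misses $pf(S)$, with $\widetilde U$ disjoint from the homotopy between $f$ and $g$. Add the new sphere $A$ to both $f$ and $g$. The sections $s_3,s_4$ over $U$ define three spheres in $Y$:
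\[
\widehat a=(a,s_3pa),\qquad b_3=(b,s_3pb),\qquad b_4=(b,s_4pb).
\]
Let $\widehat b$ be $b_3$ tubed to $-b_4$ along an arc whose image under $q$ is a null-homotopic loop, as Lemma \ref{lift}(b) allows. In $Y/\iota$, the spheres $\widehat a$ and $\widehat b$ are embedded, have trivial normal bundles, cross each other once, and miss all the hemispheres, including that of $A$. The projections $q'\widehat a$, $q\widehat b$ and $q'\widehat b$ are null-homotopic in $\Xo$, while $q\widehat a=a$.

Change $g$ by tubing its hemisphere $D_1$ to $a$, starting from a point near $E$, along an arc in $\Xo$ that avoids the product region between $a$ and $A$. This is a handle slide over $A$, so surgery on $g$ still yields $M$. Change $\widehat f$ by tubing $D_1$ to $\widehat a$ along an arc that projects to the same homotopy class, using Lemma \ref{lift}(b). Now $D_1$ crosses $\widehat b$ once. Join this crossing to $y$ by an arc in $D_1$, and tube $D_2$ to $\widehat b$ along the arc. This removes $y$ and creates no double points in $Y/\iota$. The last tubing changes neither the homotopy classes of the hemispheres of $f$ in $\Xo$ nor their Euler numbers. Hence $f\simeq g$ still holds, by (F3).
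\end{proof}

\section{The proofs of the main theorems}

Two more lemmas are needed. The first removes the nodes, following the idea of \cite{IP02}.

\begin{lemma}\label{nodes}
If there is a covering $M\to N$ of degree $d\geq5$ with at least two nodes, then there is one of the same degree with two nodes fewer.
\end{lemma}

\begin{proof}
Suppose that a circle in an oriented 4-manifold crosses a 3-sphere exactly once. Then surgery on the circle, with either framing, has the same effect as cutting along the sphere and capping off with two balls. Indeed, a regular neighborhood of their union is a punctured $S^1\times S^3$, and both operations turn it into a ball.

Over a small ball around a node, the covering is the disjoint union of the maps $(z^2,w)$ and $(z,w^2)$ and of $d-4$ trivial sheets. The reflection $(z,w)\mapsto(z,\bar w)$ lifts to it. So we can remove two such balls and their preimages, and identify the boundaries by this reflection. We obtain a covering $M'\to N'$ with two nodes fewer. The glued sphere $\Sigma\subset N'$ is covered by 3-spheres $\Sigma_1,\dots,\Sigma_{d-2}$, and cutting and capping along these spheres gives back $N$ and $M$. Number the points over a generic $y\in\Sigma$ so that $1,2\in\Sigma_1$, $\ 3,4\in\Sigma_2$, and $k+2\in\Sigma_k$ for $k\geq3$.

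The monodromy group over $N'-\Sigma$ is full. Hence there is a circle $\gamma$, off the branch surface, that crosses $\Sigma$ only at $y$ and has monodromy $(2\ 3)(4\ 5)$. Its preimage consists of circles $\gamma_1,\dots,\gamma_{d-2}$, corresponding in this order to the cycles $(1),(2\ 3),(4\ 5),(6),\dots,(d)$. Thus $\gamma_k$ crosses $\Sigma_k$ once, and it misses $\Sigma_l$ for $l>k$.

Perform surgery on $\gamma$ and, with the lifted framings, on all the $\gamma_k$. The covering extends over the new $B^2\times S^2$ as a product, branched over two disjoint spheres $\{\mathrm{pt}\}\times S^2$. By the initial remark, the new base is $N$. The same remark, applied in turn to $(\gamma_1,\Sigma_1),(\gamma_2,\Sigma_2),\dots$, shows that the new total space is $M$, because each step takes place away from the later spheres.
\end{proof}

The second lemma is due to Duan and Wang \cite{DW03}. We include its short proof.

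\begin{lemma}\label{maps}
Let $N$ be simply connected with $k=b_2(N)\geq1$. If the lattice $d\beta_N$ embeds isometrically in $\beta_M$, then there is a map $M\to N$ of degree $d$.
\end{lemma}

\begin{proof}
A basis of $H^2(N)$ defines a map $N\to Z=(\CP^\infty)^k$, which we treat as an inclusion. The pair $(Z,N)$ is 3-connected. The corresponding classes in $H^2(M)$ define a map $u\colon M\to Z$. The group $H_4(Z)$ is free and is detected by products of 2-dimensional classes, so $u_*[M]=d[N]\neq0$. The only obstruction to deforming $u$ into $N$ is the image of $[M]$ in $H_4(Z,N)\cong\pi_4(Z,N)$. It vanishes, and the resulting map has degree $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Propositions \ref{start} and \ref{symm}, $M$ is obtained from a model by surgery on a symmetrically embedded link. Proposition \ref{surgery} gives a $d$-fold covering $M\to N$ with an even number of nodes. If $d\geq5$, Lemma \ref{nodes} removes them all.
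\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A branched covering $M\to N$ has positive degree $d$. So it is injective on real cohomology and multiplies the intersection form by $d$. This shows that the conditions are necessary. For the converse, by Theorem \ref{general}, we only need maps of the stated degrees that are surjective on fundamental groups.

In case (e), choose $u\colon M\to S^1$ surjective on $\pi_1$, and an embedded circle on which $u$ has degree $d$. The Pontryagin--Thom construction on this circle gives a map $v\colon M\to S^3$. Up to a reflection of $S^3$, the map $(v,u)$ has degree $d$, which we take to be 4 or 5.

Case (b) is case (a) with the orientations reversed. In the remaining cases we apply Lemma \ref{maps}. By Donaldson's theorem \cite{Do87}, a definite $\beta_M$ is diagonalizable. Together with the classification of indefinite unimodular forms \cite{MH73}, this leaves two possibilities. If $\beta_M$ is odd, it has an orthogonal basis $\delta_1,\delta_2,\dots$ with $\delta_1^2=1$, and with $\delta_2^2=-1$ in cases (c) and (d). If $\beta_M$ is even, it contains classes $e_1,e_2$ with $e_1^2=e_2^2=0$ and $e_1\cdot e_2=1$. The following vectors span a copy of $d\beta_N$, where $k=2,3$.
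\[
\begin{array}{c|lc|lc}
 & \beta_M\text{ odd} & d & \beta_M\text{ even} & d\\ \hline
\rule{0pt}{2.6ex}\text{(a)} & k\delta_1 & 4,9 & e_1+ke_2 & 4,6\\
 & 2\delta_1+\delta_2\ \text{ if }\delta_2^2=1 & 5 & &\\
 & 3\delta_1+2\delta_2\ \text{ if }\delta_2^2=-1 & 5 & &\\ \hline
\rule{0pt}{2.6ex}\text{(c)} & 2\delta_1,\ 2\delta_2 & 4 & e_1+ke_2,\ e_1-ke_2 & 4,6\\
 & 3\delta_1+2\delta_2,\ 2\delta_1+3\delta_2 & 5 & &\\ \hline
\rule{0pt}{2.6ex}\text{(d)} & \delta_1+\delta_2,\ k(\delta_1-\delta_2) & 4,6 & e_1,\ de_2 & 4,5
\end{array}
\]
These are all the degrees in the statement.
\end{proof}

\section{Final remarks}

The version of Theorem \ref{main} for connected sums \cite[Theorem 1.3]{PZ21} follows in the same way, with the same degrees. For $N=\#_m\CP^2\#_n\CPbar^2$, assume $m\leq b_2^+(M)$ and $n\leq b_2^-(M)$. If $\beta_M$ is odd, row (a) applied to $m+n$ basis vectors gives $d=4,9$. It also gives $d=5$ when $b_2(M)\geq2(m+n)$, since each vector then has a partner of its own. If $\beta_M$ is even, it is a sum of hyperbolic planes and copies of $\pm E_8$, and we get $d=4,6$. For the planes use row (c). In $E_8$ take eight orthogonal roots, and multiply each group of four by an integral quaternion of norm 2 or 3. For $N=\#_n(S^2\times S^2)$ with $n\leq b_2^\pm(M)$, use row (d) $n$ times.

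For $N=\#_n(S^3\times S^1)$, the condition is that $\pi_1(M)$ surjects onto a free group of rank $n$. It is necessary because a map of non-zero degree has image of finite index in $\pi_1(N)$. Conversely, realize the surjection by a map to a wedge of circles, and take the preimages of one regular value in each circle. The surjection factors through the dual graph of this hypersurface, so some $n$ of its components do not disconnect $M$. Map each of them to $S^3$ with degree $d$. This extends to a map from $M$ cut open to $S^4$ minus $2n$ balls, since the only obstruction is the image of the boundary class in $\pi_3\cong H_3$ of the target, which is zero. Regluing gives a map to which Theorem \ref{general} applies, for every $d\geq4$.

For $N=S^4$, Theorem \ref{general} gives a new proof of the theorems of \cite{Pi95,IP02}. Combined with Lemma \ref{maps}, it also extends the existence criterion of \cite{BPZ26} to all simply connected bases. Like \cite{PZ21} and \cite{BPZ26}, it produces a branched covering $T^4\to\#_3(S^2\times S^2)$, contrary to the earlier non-existence statement in \cite{PS12}.

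The fifth sheet is used only in Lemma \ref{nodes}. Our argument leaves open the following question, which is raised in \cite{IP02} for $S^4$ and in \cite{PZ21} for the bases of Theorem \ref{main}.

\begin{question}
Does Theorem \ref{general} hold with an embedded branch surface when $d=4$?
\end{question}

\end{document}
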